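\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\def\a{\alpha}
\def\t{\theta}
\def\e{\varepsilon}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\S{\mathbb{S}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\Dir{\operatorname{Dir}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proofof}[1]{\medskip\noindent{\bf Proof of #1.}}{\hfill\qed\medskip}

\begin{document}
\title{Counting periodic billiard orbits in right triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every irrational right triangle the periodic billiard orbits obey a
quadratic counting law, in logarithmic mean, whose constant depends only on the
area. Suitably weighted, they equidistribute in phase space and in direction at
each interior point. With high probability an orbit takes only $O(\log^2T)$
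directions up to time $T$.
\end{abstract}
\maketitle

\section{Introduction}

The billiard flow in a polygon $P$ carries a point along straight lines at speed
one and reflects it in the sides. It preserves the Liouville measure, the
normalized product measure on $P\times\S^1$. In this article $P$ is a right
triangle of area $|P|$ whose acute angles are irrational multiples of $\pi$.
Orbits end at the acute vertices. An orbit which hits the right angle is
continued back along itself, and this counts as two reflections.

For rational polygons, Teichm\"uller theory gives much information on periodic
orbits. They are dense in phase space \cite{BGKT}. The number $N(L)$ of bands of
parallel periodic orbits of length at most $L$ lies between two multiples of
$L^2$ for large $L$ \cite{Ma1,Ma2}, and $N(L)/L^2$ converges in logarithmic mean
\cite{EMM}. Apisa computed the limit for rational right triangles \cite{Ap}.

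Finding good bounds on $N(L)$ for irrational polygons is Problem 11 of
\cite{Gu}. A recent preprint of Forni \cite{Fo} asserts that every polygon has a
periodic orbit. Hooper \cite{Ho} constructed, for each $k$, an irrational polygon
for which $N(L)$ grows at least like $L\log^kL$. In a right triangle almost every
orbit perpendicular to a side is periodic \cite{CHK}. By studying these orbits
Troubetzkoy \cite{Tr1,Tr2} proved that periodic orbits are dense in the phase
space of every irrational right triangle, and that periodic directions are dense
at all but countably many points.

We replace these density theorems by counting and equidistribution theorems. No
condition on the angles is needed other than irrationality. If the orbit of
$(x,\t)$ is periodic, let $\ell(x,\t)$ be the length of its shortest period with
an even number of reflections, and let $d(x,\t)$ be its distance from the set of
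acute vertices.

\begin{theorem}\label{point}
Let $x$ be any interior point of an irrational right triangle. Then, as $\e\to0$,
\[
\sum_{\t:\ d(x,\t)\ge\e}\frac{d(x,\t)}{\ell(x,\t)}
=\frac1\pi\log\frac1\e+O\Big(\log\log\frac1\e\Big),
\]
where $\t\in\S^1$ runs over the periodic directions at $x$. The proportion of the
sum which comes from an arc $J\subset\S^1$ tends to $|J|/2\pi$.
\end{theorem}

A \emph{band} $b$ is a maximal strip of parallel oriented periodic orbits which
hit no vertex. Write $w_b$ for its width, $\ell_b$ for its length, and $m_b$ for
the invariant probability measure on any one of its orbits.

\begin{theorem}\label{bands}
In every irrational right triangle,
\begin{align}
\sum_{w_b\ge\e}w_b^2&=\frac{2|P|}{\pi}\log\frac1\e
 +O\Big(\log\log\frac1\e\Big),\label{A}\\
\sum_{\ell_b\le L}w_b^2&=\frac{2|P|}{\pi}\log L+O(\log\log L),\label{B}\\
\sum_{w_b\ge\e}\frac{w_b}{\ell_b}&=\frac1{2\pi}\log\frac1\e
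 +O\Big(\log\log\frac1\e\Big).\label{C}
\end{align}
The measures $\sum w_b^2m_b/\sum w_b^2$, summed over $w_b\ge\e$ or over
$\ell_b\le L$, converge weakly to the Liouville measure.
\end{theorem}

Formula \eqref{A} can be read without weights. If $W(\e)$ is the number of bands
of width at least $\e$, we will see that $W(\e)=O(\e^{-2})$, and so
\[
\frac1{\log(1/\e)}\int_\e^1 s^2W(s)\,\frac{ds}s\ \longrightarrow\ \frac{|P|}\pi .
\]
Thus in logarithmic mean there are $|P|/\pi\e^2$ such bands. Counting by length
we obtain a quadratic lower bound in the same sense.

\begin{corollary}\label{length}
In every irrational right triangle
\[
\liminf_{L\to\infty}\frac1{\log L}\int_1^L\frac{N(s)}{s^2}\,\frac{ds}s
\ \ge\ \frac1{16\pi|P|}.
\]
Moreover $N(L)\ge L^2/(\log L)^A$ for some $A$ and all large $L$.
\end{corollary}

The method also applies to orbits which are not periodic. Let $\Dir_T(x,\t)$ be
the number of different directions which the orbit of $(x,\t)$ takes up to time
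$T$.

\begin{theorem}\label{slow}
For every irrational right triangle there is a constant $C$ such that, for
$T\ge2$ and $n\ge1$, the set $\{\Dir_T>n\}$ has Liouville measure at most
$C(\log T)^2/n$. Almost every orbit satisfies
$\Dir_T=O\big((\log T\log\log T)^2\big)$.
\end{theorem}

A right triangle is the configuration space of two elastic masses on a segment,
and $\Dir_T$ counts the pairs of velocities which occur. Wang, Casati and Prosen
\cite{WCP} observed numerically that this number grows about logarithmically, and
suggested that the system is not ergodic. According to the preprint \cite{OA},
which we do not use, it is ergodic. Theorem \ref{slow} shows that the slowness is
nevertheless real: most orbits need time at least $\exp(c/\sqrt\delta)$ before
their directions are $\delta$-dense.

We do not prove that $\e^2W(\e)$ converges without averaging, we give no upper
bound for $N(L)$, and we do not know if the exponent $2$ in Theorem \ref{slow} is
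optimal.

\section{Strategy}

Unless stated otherwise, constants depend only on $P$. Throughout, $\e$ is small,
\[
t:=\log(1/\e)\qquad\text{and}\qquad r:=\e/10 .
\]

Let $\a,\beta$ be the acute angles, and consider on $\C$ the quadratic
differential
\[
q=c_0\,\frac{e^{2i(\a-\beta)z}}{\cos\pi z}\,dz^2 .
\]
By the Schwarz--Christoffel formula, for a suitable $c_0>0$ the flat metric
$|q|^{1/2}$ makes the strip $0\le\Re z\le\frac12$ a copy of $P$. The hypotenuse
is $\Re z=0$, the right angle is at $\frac12$, and the acute vertices are at
$\pm i\infty$. The neighbouring strips are successive mirror images of this one.

Let $S\to\C$ be the double cover, branched over the poles $\frac12+\Z$, on which
$\sqrt q$ is single valued, and let $\iota$ be its involution. Then $S$ is a
translation surface without singular points, tiled by copies of $P$. The part
above $n\le\Re z\le n+1$ is a rhombus whose \emph{centre} lies above a pole. This
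is the invariant surface of \cite{Tr1,Tr2}. What matters for us is that
$S/\iota$ is a plane.

The metric completion of $S$ has two more points, the \emph{ends}, which
correspond to the acute vertices. Let $\rho$ be the distance to the ends. The
formula for $q$ gives
\begin{equation}\label{rho}
\rho\asymp\min\big(e^{-2\a\Im z},e^{2\beta\Im z}\big),\qquad
|q|^{1/2}\ge c\rho\,|dz|,
\end{equation}
and also $|q|^{1/2}\le C\rho\,|dz|$ at Euclidean distance at least $\frac14$ from
the poles.

Let $G$ be the group of isometries of $S$ which preserve the folding map $S\to P$.
It acts simply transitively on the tiles. A lift of $z\mapsto z+1$ generates a
subgroup $G_0$ of index four, and it rotates directions by $2\a$ modulo $\pi$. As
$\a/\pi$ is irrational, an orientation preserving element of $G$ which fixes a
direction is the identity. Therefore a billiard orbit is periodic exactly when it
unfolds to a closed straight line orbit on $S$. The primitive length of this
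closed orbit is $\ell$, and the minimum of $\rho$ on it is $d$. We use the
notation $\ell(x,\t)$, $d(x,\t)$ for $x\in S$ as well. \emph{On $S$, directions
are taken modulo $\pi$}, and are oriented by choosing $\t\in[0,\pi)$.

We begin with three elementary lemmas. The central symmetry in the first is the
one exploited in \cite{Tr1,Tr2}.

\begin{lemma}\label{cyl}
Every closed orbit on $S$ is a leaf of an embedded cylinder
$(\R/\ell\Z)\times(-w,w)$ on which $\iota$ acts by $(s,y)\mapsto(-s,-y)$. The
leaf at height $y$ has $d=w-|y|$.
\end{lemma}

Such a cylinder contains exactly two centres, both on the middle leaf. In
particular $\ell\ge c$. Each of its two halves, with either orientation, folds
injectively onto a band in phase space, and all bands arise in this way. The group
$G$ acts freely on oriented half cylinders, and $[G:G_0]=4$. So for given
$(w,\ell)$ there are as many bands as there are $G_0$-orbits of cylinders. Since
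$G_0$ acts freely on cylinders and simply transitively on centres,
\begin{equation}\label{twice}
\begin{gathered}
\text{for given $(w,\ell)$, the number of cylinders containing}\\
\text{a fixed centre is twice the number of bands.}
\end{gathered}
\end{equation}

\begin{lemma}\label{space}
For every $x\in S$ and all $\eta,L>0$, the periodic directions at $x$ satisfy
\[
\sum_{d\ge\eta}\frac1\ell\le\frac C\eta,\qquad
\sum_{L\le\ell<2L}\frac d\ell\le C .
\]
\end{lemma}

Part (a) of the next lemma is a special case of a theorem of Galperin, Kr\"uger
and Troubetzkoy \cite{GKT}.

\begin{lemma}\label{return}
{\rm(a)} A forward orbit which stays in a compact subset of $S$ is closed.

{\rm(b)} Let $\rho(x)>\e$, and let $I_\t$ be the segment of length $2r$ centred
at $x$ and perpendicular to $\t$. Let $M(\t)$ be the supremum of the number of
times that an orbit segment of direction $\t$ contained in $\{\rho\ge\e\}$ meets
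$I_\t$. Then $\{\t:M(\t)>j\}$ has measure at most $C/j$ for all integers $j\ge1$.
\end{lemma}

We now describe the main tool. A \emph{charge} is a compactly supported signed
measure $\mu$ on $\C$ of total mass zero for which $\log|z-z'|$ is
$|\mu|\times|\mu|$ integrable. A \emph{test function} is a real, continuous,
compactly supported function in the Sobolev space $H^1(\C)$. We recall the
classical formula for logarithmic energy,
\begin{equation}\label{log}
I(\mu):=-\frac1{2\pi}\iint\log|z-z'|\,d\mu\,d\mu
=\sup_u\frac{(\int u\,d\mu)^2}{\int|\nabla u|^2}.
\end{equation}
Here and below $u$ runs over nonzero test functions. By mollification, smooth
ones suffice.

Fix a compact rectangle $K\subset\C$. For $\tau=se^{2i\t}$ with $0\le s<1$ put
$k=(1+s)/(1-s)$. Let $X$ and $Y$ be the unit derivatives along and across the
direction $\t$ in the flat metric; on $\C$ they are defined up to sign. With $dA$
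the flat area, set
\begin{gather*}
D_\tau(u)=\int_{\C\setminus K}|\nabla u|^2
+\int_K\big(k(Xu)^2+k^{-1}(Yu)^2\big)\,dA,\\
E(\tau)=\sup_u\frac{(\int u\,d\mu)^2}{D_\tau(u)} .
\end{gather*}
The Dirichlet integral is conformally invariant, so $E(0)=I(\mu)$.

\begin{lemma}\label{harm}
For every $K$ and every charge $\mu$, the function $E$ is harmonic in the unit
disc.
\end{lemma}

Since $E\ge0$, it is the Poisson integral, in the variable $e^{2i\t}$, of a
positive measure $m$ on $\R/\pi\Z$ of mass $I(\mu)$. We use three standard facts
on radial limits \cite[Chapters 7 and 11]{Ru}.
\begin{itemize}
\item The absolutely continuous part of $m$ is
$\lim_{s\to1}E(se^{2i\t})\,d\t/\pi$.
\item The singular part is carried by the set where this limit is infinite.
\item The atoms are given by $m(\{\t\})=\lim_{s\to1}E(se^{2i\t})/k$.
\end{itemize}

One may think of $E$ as an electrical resistance. As $s\to1$ the rectangle $K$
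becomes a perfect conductor along the orbits of direction $\t$ and an insulator
across them. Place a charge on the disc of radius $r$ about $x$. Its energy is
about $t/2\pi$. If the orbits from the disc leave $K$, the charge escapes at
small cost. Thus nearly all of the mass of $m$ must lie in the directions in which
the charge is trapped. These are periodic directions, and their atoms are about
$d/\ell$.

The closest precedent we know is due to Eskin, Kontsevich and Zorich \cite{EKZ}.
They used potential theory on Teichm\"uller discs to show that in genus zero the
area Siegel--Veech constant depends only on the stratum; see \cite{AEZ} for the
application to right-angled billiards. Our surface has infinite type, and we use
no moduli space or invariant measure on one.

For the escape to be cheap, the orbits must not spread over too many rhombi. The
next statement is a quantitative complement to the study of strips crossing many
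rhombi in \cite{Tr1,Tr2}.

\begin{proposition}\label{cross}
Let $a,n$ be integers with $1\le n\le1/\e$. The set of $\t$ for which some orbit
segment of direction $\t$ in $\{\rho\ge\e\}$ joins $\Re z=a$ to $\Re z=a+n$ has
measure at most $Ct^2/n$.
\end{proposition}

For $x\in S$ let $\nu_{x,\e}$ be the measure on $\R/\pi\Z$ which gives mass
$d(x,\t)/\ell(x,\t)$ to each periodic direction with $d(x,\t)\ge\e$. If $x$ is a
centre put $\kappa=2$ and $\delta=1$. Otherwise put $\kappa=1$ and let $\delta$
be the distance from $x$ to the set of centres and ends.

\begin{proposition}\label{main}
Suppose $\delta\ge\sqrt\e$. The total mass $|\nu_{x,\e}|$, and the mass of the
directions with $\ell\le t^4/\e$, are both equal to
\[
\frac{\kappa t}{2\pi}+O(\log t+|\log\delta|).
\]
If $x$ is fixed and is not a centre, then $(2\pi/t)\,\nu_{x,\e}$ converges weakly
to $d\t/\pi$.
\end{proposition}

\begin{proofof}{Theorem \ref{point}}
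The directions $\t$ and $\t+\pi$ have the same $d$ and $\ell$. So the theorem is
the case $\kappa=1$ of Proposition \ref{main}.
\end{proofof}

\begin{proofof}{Theorem \ref{bands}}
For a function $\varphi\ge0$ on $P\times\S^1$, let $\varphi_b(y)$ be its mean on
the orbit of the band $b$ with $d=y$. The periodic orbits through the right angle
cover a null subset of $P$. A change of variables on each band therefore gives
\begin{equation}\label{unfold}
\int_P\ \sum_{\t\in\S^1\text{ periodic at }x}\frac{\varphi(x,\t)}{\ell(x,\t)}\,dx
=\sum_b\int_0^{w_b}\varphi_b(y)\,dy .
\end{equation}
Taking $\varphi=1_{d\ge\e}$ and using Lemma \ref{space}, we get
$\sum(w_b-\e)_+\le C/\e$. Hence $W(\e)\le C\e^{-2}$.

Now take $\varphi=d\,1_{d\ge\e}$. Summing Lemma \ref{space} over dyadic ranges of
$d$ shows that $|\nu_{x,\e}|\le Ct$ for all $x$. The set $\{\delta<\sqrt\e\}$ has
area $O(\e)$ in $P$, and $\log\delta$ is integrable. So Proposition \ref{main}
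gives
\[
\frac12\sum_b(w_b^2-\e^2)_+=\frac{|P|}\pi\,t+O(\log t),
\]
and \eqref{A} follows. Formula \eqref{C} is Proposition \ref{main} at a centre,
together with \eqref{twice}. The same arguments show that \eqref{A} and \eqref{C}
remain true when the sums are restricted to
\[
F_\e:=\{b:\ w_b\ge\e,\ \ell_b\le t^4/\e\}.
\]
With $\e=(\log L)^4/L$ this gives the lower bound in \eqref{B}. For the upper
bound use \eqref{A} with $\e=1/L$. The remaining bands contribute at most
$\sum_{\ell_b\le L}(\ell_b/L)(w_b/\ell_b)$, which is bounded by \eqref{twice} and
the second inequality of Lemma \ref{space}.

Finally let $\psi\ge0$ be continuous with compact support in
$\operatorname{int}P\times\S^1$. By \eqref{unfold}, Theorem \ref{point} and
dominated convergence,
\[
\frac1t\sum_{w_b\ge\e}\int_\e^{w_b}y\,\psi_b(y)\,dy\ \longrightarrow\
\frac{|P|}\pi\int\psi ,
\]
the last integral being for the Liouville measure. The lift of $\psi$ to
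$S\times\S^1$ is uniformly continuous. Hence $\psi_b(y)-\int\psi\,dm_b\to0$
uniformly as $w_b\to0$. Since $W(\e)\le C\e^{-2}$, we obtain the convergence for
$w_b\ge\e$ on such $\psi$. This suffices, since all the measures are
probabilities. For $\e=(\log L)^4/L$, both $\{w_b\ge\e\}$ and $\{\ell_b\le L\}$
contain $F_\e$, which carries all but $O(\log t)$ of their weight. So the
convergence holds for $\ell_b\le L$ too.
\end{proofof}

\begin{proofof}{Corollary \ref{length}}
By the Cauchy--Schwarz inequality,
\[
\sum_{F_\e}\ell_b^{-2}\ge
\frac{\big(\sum_{F_\e}w_b/\ell_b\big)^2}{\sum_{F_\e}w_b^2}
=(1+o(1))\frac t{8\pi|P|}.
\]
Take $\e=(\log L)^5/L$, so that $\ell_b\le L/\log L$ on $F_\e$. A band with
$1\le\ell_b\le L$ contributes $\frac12(\ell_b^{-2}-L^{-2})$ to the integral, and
only finitely many bands have $\ell_b<1$. This proves the first claim. If $A'$ is
a large constant, then by \eqref{A} the bands of $F_\e$ with $w_b<\e t^{A'}$
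satisfy $\sum w_b^2\ge1$. So there are at least $\e^{-2}t^{-2A'}$ of them, which
proves the second.
\end{proofof}

\begin{proofof}{Theorem \ref{slow}}
The number of reflections per unit time is bounded. We may thus assume that $T$
and $n$ are large and that $n\le CT$. Put $\e=T^{-2}$. An infinite orbit which
comes within $\e$ of an acute vertex stays within $2\e$ of it for time $\e$. By
invariance of the measure, this happens before time $T$ with probability
$O(\e T)=O(1/n)$.

Unfold the remaining orbits, starting above $0<\Re z<\frac12$, and put
$n'=\lfloor n/8\rfloor$. There are $8n'$ tiles above $|\Re z|\le n'$, and each
accounts for at most one direction in $P$. If $\Dir_T>n$, the orbit must
therefore join $\Re z=1$ to $\Re z=n'$, or $\Re z=0$ to $\Re z=-n'$. Proposition
\ref{cross} gives the first claim. The second follows from the Borel--Cantelli
lemma with $T_j=\exp(2^j)$ and $n_j=4^jj^2$, since $\Dir_T$ increases with $T$.
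\end{proofof}

\section{Proofs}

\begin{proofof}{Lemma \ref{cyl}}
The parallel translates of a closed orbit by less than $d$ are closed orbits of
the same primitive length. So the orbit lies in a maximal immersed cylinder
$(\R/\ell\Z)\times(a,b)$. If two leaves coincided, the part between them would be
a compact open subset of the connected noncompact surface $S$. Hence the cylinder
is embedded. By maximality the leaf at height $y$ has $d=\min(y-a,b-y)$. As $\rho$
is bounded, we can take $(a,b)=(-w,w)$.

Choose a leaf $\gamma$ which contains no centre. If $\iota\gamma=\gamma$, then
$\iota$ would reverse the circle $\gamma$ and so fix a point of it. Thus $\gamma$
and $\iota\gamma$ are disjoint, and $\gamma$ projects to a simple closed geodesic
in $\C$. Each pole has curvature $\pi$, so by the Gauss--Bonnet formula the disc
which it bounds contains exactly two poles. The preimage of this disc is a compact
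flat annulus with geodesic boundary $\gamma\cup\iota\gamma$, that is, a flat
cylinder. Hence $\iota$ preserves the maximal cylinder of $\gamma$. Its derivative
is $-1$, so it has the stated form for a suitable origin of $s$.
\end{proofof}

\begin{proofof}{Lemma \ref{space}}
Let $\t\ne\t'$ be periodic directions at $x$. Then
\[
\ell(x,\t)\,|\sin(\t-\t')|\ge d(x,\t').
\]
Otherwise the orbit of direction $\t$ would stay for a whole period in the
embedded cylinder of direction $\t'$, with strictly monotone height, and could not
close up.

Apply this inequality in both orders. For the directions with $d\ge\eta$, the
open arcs of length $\eta/\ell$ centred at them are disjoint. For those with
$L\le\ell<2L$, the open arcs of length $d/2\ell$ are disjoint. This proves both
bounds when the sums have at least two terms. For a single term use $d/\ell\le C$.
\end{proofof}

\begin{proofof}{Lemma \ref{return}}
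Suppose that a segment of direction $\t$ and length $T>0$ lies in
$\{\rho\ge\eta\}$. Suppose also that its endpoints lie on the perpendicular
through a point $x$, within $\eta/10$ of $x$ and at distance $h$ from each other.
The segment is the axis of an immersed rectangle $[0,T]\times(-\eta,\eta)$, and
$x$ appears on both ends of this rectangle. Joining these two copies of $x$ gives
a closed orbit. Its direction $\t'$ satisfies
\begin{equation}\label{close}
d(x,\t')\ge 9\eta/10,\qquad \ell(x,\t')\,|\sin(\t-\t')|\le h,
\end{equation}
and $\t'\ne\t$ if $h>0$.

(a) The orbit lies in some $\{\rho\ge\eta\}$ and has an accumulation point. So it
contains a segment as above, with $x$ its initial point and $h\le\eta/10$. If
$h=0$ the orbit is closed. If $h>0$ it spirals to the boundary of the cylinder of
direction $\t'$. By \eqref{close} it then passes within $h$ of every point of a
leaf with $d=2h$. Hence it contains a point with $\rho\le3h<\eta$, a
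contradiction.

(b) If $M(\t)>j$, two of the crossings of some segment are at distance at most
$2r/j$. By \eqref{close}, $\t$ is within $\pi r/(j\,\ell(x,\t'))$ of a periodic
direction $\t'$ with $d(x,\t')\ge\e/2$. Sum over $\t'$ using Lemma \ref{space}.
\end{proofof}

\begin{proofof}{Lemma \ref{harm}}
Let $\zeta=\int\sqrt q$ be a local flat coordinate. Inside $K$, the form $D_\tau$
is the Dirichlet integral in the coordinate $\zeta-\tau\bar\zeta$. Indeed, if
$e^{-i\t}\zeta=\xi_1+i\xi_2$, this coordinate is a constant multiple of
$\xi_1+ik\xi_2$. Thus $D_\tau$ is the Dirichlet integral of the conformal
structure with Beltrami coefficient $-\tau1_K\,\bar q/|q|$.

This coefficient has norm $|\tau|<1$ and is holomorphic in $\tau$. By the theorem
of Ahlfors and Bers \cite{AB}, it is the Beltrami coefficient of a unique
quasiconformal homeomorphism $f_\tau$ of $\C$ fixing $0$ and $1$, and $f_\tau(z)$
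is holomorphic in $\tau$ for each $z$. Normalized quasiconformal maps of bounded
dilatation, and their inverses, are uniformly H\"older on compact sets. So on the
support of $\mu$, locally uniformly in $\tau$,
\[
\big|\log|f_\tau(z)-f_\tau(z')|\big|\le \mathrm{const}\,\big(1+\big|\log|z-z'|\big|\big).
\]
Composition with $f_\tau$ preserves the class of test functions. By \eqref{log},
\[
E(\tau)=-\frac1{2\pi}\iint\log|f_\tau(z)-f_\tau(z')|\,d\mu\,d\mu .
\]
For $z\ne z'$ the integrand is harmonic in $\tau$. The bound above shows that the
integral is harmonic too.
\end{proofof}

\begin{proofof}{Proposition \ref{cross}}
We may assume that $a=0$ and $n\ge t^2$. Let $K=[0,n]\times[-H,H]$, where $H=Ct$
is so large that $\rho<\e/2$ for $|\Im z|\ge H$. Let $\mu$ be normalized
Euclidean length on the top of $K$ minus the same on the bottom. Integrating
along vertical lines gives $(\int u\,d\mu)^2\le(2H/n)\int|\nabla u|^2$, so
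\[
E(0)\le Ct/n .
\]
Discard the directions which make an angle less than $1/n$ with one of the
geodesics $\Re z=0$, $\Re z=n$. They have measure $O(1/n)$. We show that each
remaining $\t$ with a crossing segment satisfies
\begin{equation}\label{lower}
\liminf_{s\to1}E(se^{2i\t})\ge c/t .
\end{equation}
The absolutely continuous part of $m$ has mass at most $E(0)$, so this proves the
proposition.

Project the segment to $\C$ and shorten it to an arc $\gamma$ which meets the two
lines only at its endpoints. Consider the points of the left line whose leaf,
followed to the right, reaches the right line before it returns. They form an open
set. Let $J$ be the component containing the endpoint of $\gamma$. The arcs from
$J$ avoid the poles, since a leaf which hits a pole retraces itself. They fill an
embedded trapezoid with ends $J$ and $J'$, where $J'$ lies on the right line.

By maximality of $J$, there is an acute vertex on the boundary of the trapezoid.
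Every point of the trapezoid is within $\max(|J|,|J'|)$ of $\gamma$, so this
maximum is at least $\e$. By the condition on angles, $|J|$ and $|J'|$ differ by a
factor of at most $Cn$. We can thus choose a subtrapezoid, made of leaves and
containing $\gamma$, whose ends have flat lengths between $c\e/n$ and $\e/2$. It
lies in $\{\rho\ge\e/2\}$ and separates the top of $K$ from the bottom.

Define $u$ on $K$ to be $1$ above this subtrapezoid, $0$ below it, and affine in
the transverse coordinate inside it. Then $Xu=0$ on $K$ and $\int u\,d\mu=1$. For
$0\le\Re z\le n$ extend $u$ by $1$ above $K$ and by $0$ below $K$. The function
$g(y)=u(n+iy)$ increases from $0$ to $1$, with Lipschitz constant at most
$Cn/\e\le C\e^{-2}$. For $h>0$ put
\[
u(n+h+iy)=\frac1{2h}\int_{y-h}^{y+h}g ,
\]
and do the same on the left. Then
$|\partial_hu|\le\partial_yu\le\min(C\e^{-2},1/h)$ and $\int\partial_yu\,dy=1$.
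So the Dirichlet integral over $0<h<4n$ is at most $Ct$. Finally multiply $u$ by a
cutoff which equals $1$ for $|z|\le2n$ and vanishes for $|z|\ge4n$. We obtain a
test function with
\[
D_\tau(u)\le Ct+k^{-1}\int_K(Yu)^2\,dA .
\]
Letting $k\to\infty$ gives \eqref{lower}.
\end{proofof}

\begin{proofof}{Proposition \ref{main}}
We may assume that $x$ lies above $0\le\Re z\le1$. Let $B\subset S$ be the closed
flat disc of radius $r$ about $x$, and let $\mu_B$ be the projection to $\C$ of
its normalized area. Put $\Lambda=\log t+|\log\delta|$.

\smallskip\noindent\emph{Step 1: the charge.}
Let $R=\lceil t^3\rceil$. By \eqref{rho} there is a rectangle
$K=[-R,R]\times[-H_1,H_2]$, with $H_1,H_2\asymp t$, such that $\rho\ge\e$ on $K$
and $\rho\le C\e$ on and beyond its horizontal sides. Its preimage
$\tilde K\subset S$ is compact and contains $B$ in its interior. Let $\lambda$ be
normalized Euclidean area on the annulus $\mathcal A=\{4R<|z|<8R\}$. Define $E$
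and $m$ using $K$ and $\mu=\mu_B-\lambda$.

If $\kappa=1$, then $z$ is a univalent function of the flat coordinate $\zeta$ on
the disc of radius $c\delta$ about $x$, and its derivative at $x$ has modulus
between $c\delta$ and $C/\delta$. By Koebe's distortion theorem,
$\log|z-z'|=\log|\zeta-\zeta'|+O(\Lambda)$ on $B$. If $\kappa=2$ and
$\zeta(x)=0$, then $\log|z-z'|=\log|\zeta^2-\zeta'^2|+O(1)$ on $B$. In both cases
\begin{equation}\label{self}
-\frac1{2\pi}\iint\log|z-z'|\,d\mu_B\,d\mu_B=\frac{\kappa t}{2\pi}+O(\Lambda).
\end{equation}
The terms of $I(\mu)$ which involve $\lambda$ are $O(\log R)$. Hence
\begin{equation}\label{mass}
|m|=\frac{\kappa t}{2\pi}+O(\Lambda).
\end{equation}

\smallskip\noindent\emph{Step 2: the upper bound.}
Let $\t$ be periodic at $x$ with $d=d(x,\t)\ge\e$, and put
$a_\t=(d-r-\e/2)/\ell$. On its cylinder define
\[
u_\t(p)=\min\Big(\frac{(d(p,\t)-\e/2)_+}{\ell},\ a_\t\Big),
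\]
and put $u_\t=0$ elsewhere. By Lemma \ref{cyl} this descends to a test function on
$\C$. It is supported in $\{\rho\ge\e/2\}$, it equals $a_\t$ on the support of
$\mu_B$, and $\int_\C|\nabla u_\t|^2=a_\t$.

For $\t\ne\t'$ the gradients of $u_\t$ and $u_{\t'}$ lie along lines which meet at
the constant angle $\t'-\t$. Therefore, by Stokes' theorem,
\[
\int\nabla u_\t\cdot\nabla u_{\t'}=\cot(\t'-\t)\int du_\t\wedge du_{\t'}=0 .
\]
Let $\lambda'$ be normalized area on a Euclidean unit disc which lies in
$\{\rho<\e/2\}$, at distance between $1$ and $Ct$ from the support of $\mu_B$.
Apply \eqref{log} to the charge $\mu_B-\lambda'$ and to a finite sum of the
$u_\t$. It gives $\sum a_\t\le I(\mu_B-\lambda')$. By \eqref{self} and Lemma
\ref{space},
\begin{equation}\label{upper}
|\nu_{x,\e}|\le\sum a_\t+\e\sum_{d\ge\e}\frac1\ell
\le\frac{\kappa t}{2\pi}+O(\Lambda).
\end{equation}

\smallskip\noindent\emph{Step 3: an inequality outside $K$.}
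Let $\sigma$ be a probability measure on $\partial K$ whose density with respect
to Euclidean length is at most $Q$, where $Q\ge1$. We claim that
\begin{equation}\label{trace}
\Big(\int u\,d\sigma-\int u\,d\lambda\Big)^2\le C\log(QR)\int_{\C\setminus K}|\nabla u|^2 .
\end{equation}
Let $\sigma_j$ be the part of $\sigma$ on the $j$th side. The line containing this
side bounds an open half plane disjoint from $K$. This half plane contains a disc
of radius $R$ lying in $\mathcal A$; let $\lambda_j$ be its normalized area. The
density bound gives $\int\log^+(1/|z-z'|)\,d\sigma_j(z')\le\log Q+C$ for all $z$,
and all distances involved are $O(R)$. Hence
$I(\sigma_j-|\sigma_j|\lambda_j)\le C\log(QR)$.

Apply \eqref{log} to this charge and to the even reflection of the restriction of
$u$ to the half plane. The scale invariant Poincar\'e inequality on $\mathcal A$
gives $(\int u\,d\lambda_j-\int u\,d\lambda)^2\le C\int_{\mathcal A}|\nabla u|^2$.
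Adding over the four sides proves \eqref{trace}.

\smallskip\noindent\emph{Step 4: directions in which the charge escapes.}
Let $\Theta$ be the set of $\t$ for which some forward orbit from $B$ stays in
$\tilde K$. Fix $\t\notin\Theta$. By compactness all orbits from $B$ leave
$\tilde K$ within a bounded time. Move each point of $B$ to its first hit on
$\partial\tilde K$, and project to $\C$. Let $\sigma$ be the resulting image of
normalized area. Integrating $Xu$ along the orbits, for smooth $u$ we find
\[
\Big|\int u\,d\mu_B-\int u\,d\sigma\Big|\le C'\|Xu\|_{L^2(K,dA)}
\le C'\big(D_\tau(u)/k\big)^{1/2},
\]
with $C'$ independent of $u$ and $k$. By \eqref{trace},
\begin{equation}\label{ac}
\limsup_{s\to1}E(se^{2i\t})\le C\log(QR)
\end{equation}
whenever $Q\ge1$ bounds the density of $\sigma$.

Let $M'(\t)$ be the greatest number of times that an orbit segment of direction
$\t$ in $\tilde K$ meets the diameter $I_\t$ of $B$. It is finite because the exit
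times are bounded, and $1\le M'\le M$. Such a segment spends time at most $2rM'$
in $B$. So the points of $B$ which first hit $\partial\tilde K$ in a given arc
have area at most $2rM'$ times the flat length of the arc. On $\partial K$ we have
$|q|^{1/2}\le C\rho\,|dz|$. Thus the Euclidean density of $\sigma$ is at most
$CM'\rho/\e$.

We can therefore always take $Q=CM'/\e$. In particular the left side of \eqref{ac}
is finite for every $\t\notin\Theta$, so the singular part of $m$ is carried by
$\Theta$. If no orbit from $B$ first hits the boundary on a vertical side, we can
take $Q=CM'$. By Proposition \ref{cross} this holds outside a set of directions of
measure $O(t^2/R)=O(1/t)$. Lemma \ref{return}(b) gives $\int\log M\,d\t\le C$, and
we will see in Step 5 that $\Theta$ is countable. Hence the absolutely continuous
part of $m$ has mass at most
\begin{equation}\label{acmass}
C\Big(\log R+\int\log M\,d\t+t\cdot\frac1t\Big)\le C\log t .
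\end{equation}

\smallskip\noindent\emph{Step 5: directions in which the charge is trapped.}
Let $\t\in\Theta$. By Lemma \ref{return}(a) some orbit through $B$ is closed and
lies in $\tilde K$. It is at distance at least $\e$ from the ends. So its cylinder
contains $B$, and $\t$ is periodic at $x$ with $d=d(x,\t)\ge\e-r$. By Lemma
\ref{space}, $\Theta$ is countable. The $\e/2$-neighbourhood of the closed orbit
is embedded and has area $\e\ell$. By \eqref{rho} it lies above $|\Re z|\le R+C$.
Hence
\[
\ell\le CR/\e\le t^4/\e .
\]

We claim that
\begin{equation}\label{atom}
m(\{\t\})\le(d+r)/\ell .
\end{equation}
The leaf of the cylinder at distance $\e/2$ from the ends has a point with
$\rho=\e/2$. Take a small closed disc $B'$ about this point, lying in the cylinder
and disjoint from $\tilde K$, on which $d(\cdot,\t)<\e$. Define $\mu_{B'}$ like
$\mu_B$. On $B\cup B'$ the function $d(\cdot,\t)$ takes its values in $(0,d+r]$.

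For smooth $u$ let $\bar u(y)$ be the mean of $u$ on a leaf at distance $y$ from
the ends. The two such leaves are exchanged by $\iota$, so this is well defined.
On each leaf $|u-\bar u|$ is at most the integral of $|Xu|$ over the leaf. With
norms taken in $L^2(\C,dA)$, the Cauchy--Schwarz inequality gives
\[
|\bar u(y)-\bar u(y')|\le\big(|y-y'|/\ell\big)^{1/2}\|Yu\| .
\]
Averaging over $B$ and $B'$, we get
\[
\Big|\int u\,d\mu_B-\int u\,d\mu_{B'}\Big|
\le\Big(\frac{d+r}\ell\Big)^{1/2}\|Yu\|+C'\|Xu\| .
\]
The Poincar\'e inequality on a large disc minus $K$ gives
\[
\Big(\int u\,d\mu_{B'}-\int u\,d\lambda\Big)^2\le C'\int_{\C\setminus K}|\nabla u|^2 .
\]
Again the constants $C'$ do not depend on $u$ or $k$. Since
$\|Xu\|^2\le D_\tau(u)$ and $\|Yu\|^2\le kD_\tau(u)$, we conclude that
\[
E(se^{2i\t})^{1/2}\le\big(k(d+r)/\ell\big)^{1/2}+C'' .
\]
Dividing by $k^{1/2}$ and letting $s\to1$ proves \eqref{atom}.

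\smallskip\noindent\emph{Step 6: the count.}
Let $\nu'$ be the part of $\nu_{x,\e}$ with $\ell\le t^4/\e$. By Lemma
\ref{space}, the sums $\sum_{d\ge\e/2}r/\ell$ and $\sum_{\e/2\le d<\e}d/\ell$ are
bounded. So \eqref{acmass} and \eqref{atom} show that
\[
m\le\nu'+m'\le\nu_{x,\e}+m'
\]
for a positive measure $m'$ of mass $O(\log t)$. Together with \eqref{mass} and
\eqref{upper}, this proves both mass formulas. It also shows that $m-\nu_{x,\e}$
has total variation $O(\Lambda)$.

\smallskip\noindent\emph{Step 7: equidistribution.}
Fix $x$ which is not a centre, and fix $\tau$. Take the flat coordinate with
$\zeta(x)=0$. Choose $\eta>0$, independent of $\e$, so small that the ellipse
$|\zeta-\tau\bar\zeta|\le\eta$ projects injectively to $\C$. For small $\e$ its
projection lies in $K$. The test function
\[
u=\min\Big(\log^+\frac\eta{|\zeta-\tau\bar\zeta|},\ \log\frac\eta{2r}\Big),
\]
extended by zero outside the ellipse, equals $\log(\eta/2r)$ on $B$ and has
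$D_\tau(u)=2\pi\log(\eta/2r)$. Hence
$\liminf_{\e\to0}(2\pi/t)E(\tau)\ge1$.

By \eqref{mass}, any weak limit of $(2\pi/t)\,m$ is a probability measure. Its
Poisson integral is at least $1$ everywhere and equals $1$ at the origin, so it is
constant. The limit is therefore $d\t/\pi$. By Step 6 the same is true of
$(2\pi/t)\,\nu_{x,\e}$.
\end{proofof}

\end{document}
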